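\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title[The Cohn-Vossen inequality on K\"ahler manifolds]{A Gauss-Bonnet formula and the Cohn-Vossen inequality for K\"ahler manifolds with nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cohn-Vossen inequality $\int_M c_n\le\chi(M)$, in every dimension, for complete K\"ahler manifolds with nonnegative bisectional curvature and Euclidean volume growth. It follows from an exact formula. The scale invariant integrals of the Chern forms $c_0,\dots,c_n$ have nonnegative limits, which we compute, and these limits add up to the Euler characteristic.
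\end{abstract}

\maketitle

\section{Introduction}

Cohn-Vossen \cite{CV} proved that a complete noncompact surface with nonnegative curvature satisfies $\frac1{2\pi}\int K\le\chi$. In search of a higher dimensional version, Yau \cite{Yau} posed the following problem.

\begin{question}\label{q1}
Let $M$ be a complete manifold of real dimension $m$ with nonnegative Ricci curvature. Does $r^{2k-m}\int_{B(r)}\sigma_k$ stay bounded as $r\to\infty$, where $\sigma_k$ is the $k$-th elementary symmetric function of the Ricci tensor?
\end{question}

The answer is no. Yang \cite{Yang} gave counterexamples with $k\ge2$, and the case $k=1$ was disproved in \cite{HZ,Xu}. On a K\"ahler manifold of complex dimension $n$, Yang proposed to study $r^{2k-2n}\int_{B(r)}\Ric^k\wedge\omega^{n-k}$ instead. Liu \cite{Liu2} bounded these quantities under nonnegative bisectional curvature and Euclidean volume growth. Datar, Pingali and Seshadri \cite{DPS} proved that $\int\Ric^n$ is finite under positive bisectional curvature. Positive Ricci curvature is not enough for this \cite{LZ}.

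These are finiteness statements, and the Euler characteristic does not appear in them. Since the top Chern form $c_n$ of a K\"ahler metric is its Gauss-Bonnet-Chern form, the inequality of Cohn-Vossen itself leads to the next question.

\begin{question}\label{q2}
Let $M^n$ be a complete noncompact K\"ahler manifold with nonnegative bisectional curvature. Is $\int_Mc_n\le\chi(M)$? If so, what accounts for the difference?
\end{question}

In low dimensions and under nonnegative \emph{sectional} curvature, the inequality goes back to Poor \cite{Poor} and Walter \cite{Wal}. Their proofs use convex exhaustions and the pointwise sign of the Gauss-Bonnet integrands. Bisectional curvature gives no real convexity, and the top Chern form of a Griffiths positive bundle can be negative \cite{Du}. To our knowledge Question \ref{q2} has been open for every $n\ge2$, even under Euclidean volume growth.

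In this paper we answer both parts of Question \ref{q2}, in all dimensions, when the asymptotic volume ratio $\nu$ is positive. We show that the limits
\[
\Lambda_k=\lim_{r\to\infty}(\pi r^2)^{k-n}\int_{B(r)}c_k\wedge\omega^{n-k}
\]
exist, where for $1<k<n$ the ball is replaced by a continuous radial cutoff. They are given by
\[
\sum_{k=0}^n\Lambda_kz^k=\prod_{j=1}^n\frac{1+(d_j-1)z}{d_j}
\]
for certain numbers $d_j\ge1$ attached to $M$. In particular they are nonnegative, and
\begin{equation}\label{GB}
\chi(M)=\nu+\Lambda_1+\dots+\Lambda_{n-1}+\int_Mc_n
\end{equation}
(see Theorem \ref{main}). For $n=1$ this is the classical relation between total curvature and area growth. The formula gives the sharp inequality
\[
0\le\int_Mc_n\le(1-\nu^{1/n})^n<\chi(M)
\]
(see Corollary \ref{CVcor}). It also shows that Question \ref{q1} has a positive answer with an optimal universal constant once $\sigma_k$ is replaced by the Chern form, and it gives a splitting theorem in each degree (see Corollary \ref{gap}).

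The closest earlier results concern $k=0$ and $k=1$. Liu \cite{Liu3} proved that the scaled average of the scalar curvature has a limit. Shi \cite{Shi} computed this limit and $\nu$ in terms of the $d_j$, and identified the $d_j$ with the minimal degrees of polynomial growth holomorphic functions. For $k\ge2$ the integrand is nonlinear in the curvature and the tangent cones at infinity may be singular, so curvature can be lost in a blow-down. Powers of the Ricci form are in fact not determined by the $d_j$ (see Remark \ref{ricci}). Our main point is that no such loss occurs for $c_k$ (see Proposition \ref{continuity}).

We do not settle Question \ref{q2} when $\nu=0$. In that range we treat only steady solitons, for which we prove the equality $\int_Mc_n=\chi(M)$ (see Theorem \ref{steady}).

\section{Results on the K\"ahler-Ricci flow}

This section fixes the notation and records the known results that we use.

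We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, $dV=\omega^n/n!$ and $dd^c=\sqrt{-1}\partial\bar\partial$. Thus $\omega=dd^c(r^2/2)$ on flat $\C^n$, and $|\nabla F|^2=2|\partial F|^2$ for a real function $F$. The curvature of $T^{1,0}M$ is the matrix of $(1,1)$-forms
\[
\Theta^\alpha_\beta=\sqrt{-1}R^\alpha_{\beta i\bar j}\,dz^i\wedge d\bar z^j,\qquad R^\alpha_{\beta i\bar j}=-\partial_{\bar j}\Gamma^\alpha_{i\beta}.
\]
Its trace is the Ricci form $\Ric$. We denote the Ricci endomorphism of $T^{1,0}M$ by $\Rc$, its eigenvalues by $\kappa_1\le\dots\le\kappa_n$, and its trace by $S$. From now on $\sigma_k(A)$ is the sum of the principal $k\times k$ minors of a matrix $A$, whose entries may be forms of even degree. Then
\[
c_k=\sigma_k(\Theta/2\pi),\qquad \Ric^k\wedge\omega^{n-k}=k!\,(n-k)!\,\sigma_k(\Rc)\,dV.
\]

Let $\E_n$ be the class of complete K\"ahler manifolds of complex dimension $n$ with nonnegative bisectional curvature and
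\[
\nu=\lim_{r\to\infty}(\pi r^2)^{-n}\int_{B(r)}\omega^n>0.
\]
Here $r$ is the distance from a fixed point $o$, and $B(r)$ is the ball about $o$. Every $M\in\E_n$ is biholomorphic to $\C^n$ \cite{Liu1}, so $\chi(M)=1$.

\begin{theorem}[\textbf{Bounds for powers of the Ricci form} \cite{Liu2}]\label{liu}
If $M\in\E_n$, there is a constant $C$ such that
\[
\int_{B(r)}\Ric^k\wedge\omega^{n-k}\le Cr^{2n-2k}
\]
for all $r\ge1$ and $0\le k\le n$.
\end{theorem}

The K\"ahler-Ricci flow is the equation $\partial_t\omega_t=-\Ric_t$. We write $\operatorname{dist}_t$ and $B_t(x,L)$ for the distance and the balls of $g(t)$.

\begin{theorem}[\textbf{Existence of the flow} \cite{LT1,LT2}]\label{flow}
If $(M,g)\in\E_n$, there are $a>0$ and a smooth K\"ahler-Ricci flow $g(t)$ on $M\times[0,\infty)$ with $g(0)=g$. Each $g(t)$ is complete and has nonnegative bisectional curvature, and for $t>0$
\begin{equation}\label{type3}
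|\Rm|\le a/t,\qquad \operatorname{inj}_{g(t)}\ge\sqrt{t/a}.
\end{equation}
\end{theorem}

The metrics $g(t)$ decrease in $t$. Hamilton's distance estimate \cite{Ham2} and (\ref{type3}) give
\begin{equation}\label{dist}
\operatorname{dist}_0-C(n,a)\sqrt t\le\operatorname{dist}_t\le\operatorname{dist}_0.
\end{equation}

\begin{theorem}[\textbf{Consequences of Cao's Harnack inequality}]\label{cao}
Let $g(t)$, $t>0$, be a complete K\"ahler-Ricci flow on a simply connected manifold, with nonnegative bisectional curvature and $|\Rm|\le a/t$.

(1) For each point $x$ and each $j$, the function $t\kappa_j(x,t)$ is nondecreasing \cite{Cao1,CT}.

(2) The flow is the product of a flat $\C^m$, $m\ge0$, and a flow with positive Ricci curvature \cite{Cao3}.

(3) Suppose that $\Ric>0$ and that $tS(p,t)$ is constant in $t$ for some point $p$. Then the flow is an expanding gradient soliton centered at $p$ \cite{Cao2,Ni,CT}. That is, for each $t>0$ there is a real function $F=F_t$ with
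\begin{equation}\label{soliton}
dd^cF=\omega_t+t\Ric_t,\qquad \nabla_i\nabla_jF=0,\qquad F(p)=0,\qquad dF(p)=0.
\end{equation}
\end{theorem}

Part (3) is the equality case of the trace Harnack inequality. The Harnack expression vanishes at $p$ for the zero vector. By the strong maximum principle its minimum over all vectors vanishes everywhere, and the minimizing vector field is $\nabla^{1,0}F/t$.

For $M\in\E_n$ we fix a flow as in Theorem \ref{flow} and define
\begin{equation}\label{degrees}
d_j=1+\lim_{t\to\infty}t\kappa_j(o,t).
\end{equation}
The limits exist and $1\le d_j<\infty$, by Theorem \ref{cao}(1) and (\ref{type3}). These are the numbers that Shi \cite{Shi} identifies with minimal degrees, although we will not need that fact. The next statement is known \cite{CT,Shi}. We include the short deduction of the form that we use.

\begin{proposition}[\textbf{Blow-down of the flow}]\label{blowdown}
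Let $M\in\E_n$ and $R_i\to\infty$. A subsequence of the flows $g_i(t)=R_i^{-2}g(R_i^2t)$, based at $o$, converges smoothly for $t>0$ to a complete K\"ahler-Ricci flow $(N,h(t),p)$ with nonnegative bisectional curvature that satisfies (\ref{type3}). For each $t>0$ there is a function $F=F_t$ on $N$ satisfying (\ref{soliton}), and the eigenvalues of $I+t\Rc$ at $p$ are $d_1,\dots,d_n$. Moreover, with $C=C(n,a)$,
\begin{equation}\label{Fbounds}
|dd^cF|\le C,\qquad |\partial F|^2\le F+Ct,\qquad 0\le\sqrt{2F}-\operatorname{dist}_t(p,\cdot)\le C\sqrt t.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{blowdown}]
The bounds (\ref{type3}) are scale invariant, so Hamilton's compactness theorem \cite{Ham1} gives the limit. A loop in $N$ lies in a ball $B_1(p,L)$. For large $t$ this ball is contained in $B_t(p,\sqrt{t/a})$, which is contractible. So $N$ is simply connected.

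By (\ref{degrees}), $t\kappa_j(p,t)=d_j-1$ for all $t$. We split $N$ by Theorem \ref{cao}(2) and apply Theorem \ref{cao}(3) to the curved factor. On the flat factor we use half the squared distance from $p$. The sum of the two functions satisfies (\ref{soliton}).

The first bound in (\ref{Fbounds}) follows from (\ref{type3}). Differentiating (\ref{soliton}) gives $t\nabla_iS=-R_{i\bar j}\nabla_jF$ in a unitary frame, and hence $|\partial F|^2+t^2S-F$ is constant. Evaluating it at $p$ gives the second bound. This says that $\sqrt{2F+2Ct}$ is $1$-Lipschitz, which gives the upper bound for $\sqrt{2F}$. The lower bound holds because the real Hessian of $F$ is at least $h(t)$.
\end{proof}

\section{The Gauss-Bonnet formula and Question 1.2}

Define forms $\Phi_{k,l}$ of bidegree $(k-l,k-l)$ by
\begin{equation}\label{Phi}
\sigma_k(\Theta+\lambda\Rc)=\sum_{l=0}^k\lambda^l\,\Phi_{k,l},
\end{equation}
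and put $\Phi_{k,l}=0$ for $l>k$. Thus $\Phi_{k,0}=(2\pi)^kc_k$. We will see that $\Phi_{k,1}$ governs the evolution of $c_k$ under the flow, and that the forms $\Phi_{k,l}$ with $l\ge1$ are the error terms in a localization formula. We begin by estimating all of them.

\begin{proposition}[\textbf{Pointwise bounds}]\label{pointwise}
If the bisectional curvature is nonnegative, then
\[
|\Phi_{k,l}|\le C(n)\,\sigma_k(\Rc),\qquad |\Phi_{k,0}\wedge\Ric|\le C(n)\,\sigma_{k+1}(\Rc).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pointwise}]
Choose a unitary frame in which $\Rc$ is diagonal. For a unit vector $v$, the Hermitian matrix $(R_{\alpha\bar\beta v\bar v})$ is nonnegative. The sum of these matrices over a unitary basis containing $v$ is $\Rc$, by the K\"ahler symmetries. So the diagonal entries satisfy $R_{\alpha\bar\alpha v\bar v}\le\kappa_\alpha$, and therefore $|R_{\alpha\bar\beta v\bar v}|\le\sqrt{\kappa_\alpha\kappa_\beta}$. Polarizing in $v$ and using $R_{\alpha\bar\beta i\bar j}=R_{i\bar j\alpha\bar\beta}$, we obtain
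\begin{equation}\label{components}
|R_{\alpha\bar\beta i\bar j}|\le C\sqrt{\kappa_\alpha\kappa_\beta},\qquad |R_{\alpha\bar\beta i\bar j}|\le C\sqrt{\kappa_i\kappa_j}.
\end{equation}

For a set $I$ of indices write $\kappa_I=\prod_{i\in I}\kappa_i$. The $(\alpha,\beta)$ entries of both $\Theta$ and $\Rc$ have norm at most $C\sqrt{\kappa_\alpha\kappa_\beta}$. In each term of the principal minor indexed by $I$, every element of $I$ occurs once as a row and once as a column. Such a term has norm at most $C\kappa_I$. This proves the first bound.

For the second bound we use the other inequality in (\ref{components}), together with $R_{i\bar j}=\kappa_i\delta_{ij}$. They show that the coefficient of $dz^I\wedge d\bar z^J$ in $\Phi_{k,0}\wedge\Ric$, where $|I|=|J|=k+1$, is at most $C\sqrt{\kappa_I\kappa_J}\le C\sigma_{k+1}(\Rc)$.
\end{proof}

Along the flow, $\sigma_k(\Rc)$ may be as large as $t^{-k}$ at some points. Its integral is much smaller. The proof is the integration by parts of Chern, Levine and Nirenberg \cite{CLN}.

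\begin{proposition}[\textbf{Logarithmic bounds along the flow}]\label{mass}
Let $g(t)$, $0<t\le1$, be a complete K\"ahler-Ricci flow with nonnegative bisectional curvature and $|\Rm|\le a/t$. Then for every point $x$, every $L>0$ and $0\le k\le n$,
\[
\int_{B_1(x,L)}\sigma_k(\Rc_t)\,dV_t\le C(n,a,L)\log^k(e/t).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{mass}]
Put
\[
u_t=\log\frac{\omega_t^n}{\omega_1^n}=\int_t^1S(\cdot,s)\,ds,\qquad v_t=\int_t^1u_s\,ds.
\]
Then $0\le u_t\le C\log(1/t)$ and $0\le v_t\le C$. Also
\begin{equation}\label{potentials}
\Ric_t=\Ric_1-dd^cu_t,\qquad \omega_t=\omega_1+(1-t)\Ric_1-dd^cv_t,
\end{equation}
and $\Ric_1\le C\omega_1$.

Since $g(1)$ has bounded curvature, there is a smooth function within distance $C$ of $\operatorname{dist}_1(x,\cdot)$ whose gradient and Hessian are bounded by $C$ \cite{Tam}. From it we obtain cutoff functions $0\le\eta_1,\dots,\eta_{n+1}\le1$ supported in $B_1(x,L+C)$, such that $\eta_1=1$ on $B_1(x,L)$, $\eta_{j+1}=1$ on the support of $\eta_j$, and $|dd^c\eta_j|_{g(1)}\le C$.

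Let $T$ be a wedge product of $n-1$ closed nonnegative $(1,1)$-forms. Using (\ref{potentials}) and moving $dd^c$ onto $\eta_j$, we get
\begin{align*}
\int\eta_j\Ric_t\wedge T&\le C\log(e/t)\int\eta_{j+1}\,\omega_1\wedge T,\\
\int\eta_j\,\omega_t\wedge T&\le C\int\eta_{j+1}\,\omega_1\wedge T.
\end{align*}
Start from $\int\eta_1\Ric_t^k\wedge\omega_t^{n-k}$ and replace the $n$ factors by $\omega_1$ one at a time. The result is at most $C\log^k(e/t)\int\eta_{n+1}\omega_1^n$. The last integral is bounded by Bishop's volume comparison.
\end{proof}

The next proposition is the key estimate. Its constant does not depend on the curvature of $g(0)$, so it applies uniformly to a blow-down sequence.

\begin{proposition}[\textbf{Continuity of the Chern forms at $t=0$}]\label{continuity}
Let $g(t)$ be as in Proposition \ref{mass}, and assume that it is smooth up to $t=0$. Let $0<\tau\le1$, and let $\eta$ be a smooth function with compact support in $B_1(x,L)$ such that $|\eta|+|dd^c\eta|_{g(\tau)}\le A$. Put
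\[
\mathcal I(t)=\int\eta\,c_k(g(t))\wedge\omega_t^{n-k}.
\]
Then
\[
|\mathcal I(\tau)-\mathcal I(0)|\le C(n,a,L)\,A\,\tau\log^n(e/\tau).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{continuity}]
The Hermitian metric on $T^{1,0}M$ evolves by $g^{-1}\partial_tg=-\Rc$. The transgression formula of Bott and Chern \cite{BC} gives
\[
\partial_t\,\sigma_k(\Theta)=dd^c\Big(\frac{d}{d\lambda}\Big|_{\lambda=0}\sigma_k(\Theta+\lambda\Rc)\Big)=dd^c\Phi_{k,1}.
\]
For $k=1$ this is the familiar equation $\partial_t\Ric=dd^cS$. Since $\omega_t$ is closed, integration by parts yields
\[
(2\pi)^k\,\mathcal I'(t)=\int dd^c\eta\wedge\Phi_{k,1}\wedge\omega_t^{n-k}-(n-k)\int\eta\,\Phi_{k,0}\wedge\Ric_t\wedge\omega_t^{n-k-1}.
\]
The second term is absent when $k=n$.

For $t\le\tau$ we have $g(t)\ge g(\tau)$, and so $|dd^c\eta|_{g(t)}\le A$. Propositions \ref{pointwise} and \ref{mass} now give
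\[
|\mathcal I'(t)|\le CA\int_{B_1(x,L)}\big(\sigma_k(\Rc_t)+\sigma_{k+1}(\Rc_t)\big)\,dV_t\le CA\log^n(e/t),
\]
where $\sigma_{n+1}=0$. Integrating over $(0,\tau]$ proves the proposition.
\end{proof}

Next we compute on solitons. The following is a noncompact form of the localization formulas of Bott \cite{Bott} and Duistermaat and Heckman \cite{DH}, and it is proved by the standard deformation argument. The integral of a form of mixed degree means the integral of its top degree part.

\begin{proposition}[\textbf{Localization}]\label{local}
Let $(N,\omega)$ be a complete K\"ahler manifold with bounded curvature and $\Ric\ge0$. Let $F$ be a real function such that $X=\nabla^{1,0}F$ is holomorphic and $A=\nabla X$ is bounded and positive definite. Assume that $F(p)=0$ and $X(p)=0$. Let $B=A-bI$ for a constant $b$. Then for all $\lambda>0$ and $s\ge0$,
\begin{equation}\label{loc}
\int_N\sigma_k(\Theta+\lambda B)\,e^{\omega-\lambda F}\,e^{s(dd^cF-\lambda|X|^2)}=(2\pi)^n\lambda^{k-n}\,\frac{\sigma_k(B(p))}{\det A(p)},
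\end{equation}
where $|X|^2=|\partial F|^2$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{local}]
The function $F$ is strictly convex and has its minimum at $p$. So outside any neighborhood of $p$ we have $F\ge c\operatorname{dist}(p,\cdot)$ and $|X|\ge c$ for some $c>0$. Also $|X|$ grows at most linearly, and the volume grows at most polynomially. Hence all the forms integrated below decay exponentially, and Stokes' theorem applies to them.

The operator $D=\bar\partial-\sqrt{-1}\lambda\,\iota_X$ is an antiderivation, and $D^2=0$ because $X$ is holomorphic. We have $\iota_X\omega=\sqrt{-1}\,\bar\partial F$. From $A^\alpha_\beta=\partial_\beta X^\alpha+\Gamma^\alpha_{\beta i}X^i$ we get $\iota_X\Theta=-\sqrt{-1}\,\bar\partial A$. Together with $\bar\partial\Theta=0$, these identities give
\[
D(\omega-\lambda F)=0,\qquad D(\Theta+\lambda B)=0.
\]
Thus $\alpha=\sigma_k(\Theta+\lambda B)e^{\omega-\lambda F}$ is $D$-closed.

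Put $\beta=-\sqrt{-1}\,\partial F$, so that $D\beta=dd^cF-\lambda|X|^2$. The left side of (\ref{loc}) is $\int\alpha e^{sD\beta}$, and its derivative in $s$ is $\int D(\beta\,\alpha\,e^{sD\beta})$. The top degree part of this integrand is $\bar\partial$ of an $(n,n-1)$-form, so it is exact. Therefore the left side of (\ref{loc}) does not depend on $s$.

Now let $s\to\infty$. The contribution from outside a neighborhood of $p$ tends to zero. In holomorphic coordinates centered at $p$ with $g_{i\bar j}(p)=\delta_{ij}$, we have $|X|^2=|A(p)z|^2+O(|z|^3)$. A term containing $(s\,dd^cF)^j$ contributes $O(s^{j-n})$, so only $j=n$ survives. Its limit is
\[
\lambda^k\sigma_k(B(p))\,\det A(p)\int_{\C^n}e^{-\lambda|A(p)z|^2}\,dV.
\]
The Gaussian integral equals $(2\pi/\lambda)^n(\det A(p))^{-2}$, which gives (\ref{loc}).
\end{proof}

We can now state the main theorem.

\begin{theorem}[\textbf{The Gauss-Bonnet formula}]\label{main}
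Let $M\in\E_n$, let $d_1,\dots,d_n$ be given by (\ref{degrees}), and put
\[
\Lambda_k=\frac{\sigma_k(d_1-1,\dots,d_n-1)}{d_1\cdots d_n},\qquad 0\le k\le n.
\]

(1) The form $c_n$ is absolutely integrable, and
\[
\int_Mc_n=\Lambda_n=\prod_{j=1}^n\Big(1-\frac1{d_j}\Big).
\]

(2) If $k<n$, then for every continuous function $\varphi$ with compact support in $[0,\infty)$,
\[
\lim_{R\to\infty}(\pi R^2)^{k-n}\int_M\varphi(r/R)\,c_k\wedge\omega^{n-k}=\Lambda_k\int_0^\infty\varphi(\rho)\,d(\rho^{2n-2k}).
\]
For $k=0,1$ one may also take $\varphi$ to be the indicator function of $[0,1]$.

(3) We have $\Lambda_k\ge0$, $\Lambda_0=\nu$ and $\Lambda_0+\dots+\Lambda_n=\chi(M)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Put $m=n-k$. By Proposition \ref{pointwise} and Theorem \ref{liu},
\begin{equation}\label{variation}
\int_{B(R)}|c_k\wedge\omega^m|\le CR^{2m}\qquad(R\ge1).
\end{equation}
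For $\psi\in C_c^\infty(\mathbb R)$ define $E_0(\psi)=\psi(0)$, and
\[
E_m(\psi)=\int_0^\infty\psi(y)\,d(y^m)\qquad(m\ge1).
\]
The Laplace transform of the distribution $E_m$ is $m!\,\lambda^{-m}$. We will prove that
\begin{equation}\label{goal}
\lim_{R\to\infty}R^{-2m}\int_M\psi\Big(\frac{r^2}{2R^2}\Big)\,c_k\wedge\omega^m=(2\pi)^m\Lambda_kE_m(\psi).
\end{equation}

It is enough to show that every sequence $R_i\to\infty$ has a subsequence along which (\ref{goal}) holds. So we may assume that $g_i(t)=R_i^{-2}g(R_i^2t)$ converges to $(N,h(t),p)$ as in Proposition \ref{blowdown}. Choose $L\ge2$ such that $\psi(y)=0$ for $y\ge(L-1)^2/2$. Fix $\tau\in(0,1]$, and let $F=F_\tau$. Below, the constants $C$ may depend on $M$ and $\psi$, but not on $\tau$ or $i$. By (\ref{Fbounds}) and $h(1)\le h(\tau)$, the support of $\psi(F)$ lies in the closed $h(1)$-ball of radius $L-1$ about $p$.

\vskip 1mm

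(\textbf{Step I}) \emph{The integral on the soliton.} Apply Proposition \ref{local} to $(N,h(\tau))$ with $A=I+\tau\Rc$, $B=\tau\Rc$ and $s=0$. In the notation (\ref{Phi}), it says that for all $\lambda>0$,
\[
\sum_{l=0}^k(\lambda\tau)^l\int_Ne^{-\lambda F}\,\Phi_{k,l}\wedge\frac{\omega_\tau^{m+l}}{(m+l)!}=(2\pi)^n\Lambda_k\,\lambda^{-m}.
\]
The push-forwards under $F$ of the top degree forms $\Phi_{k,l}\wedge\omega_\tau^{m+l}$ are signed measures on $[0,\infty)$ of polynomial growth. A tempered distribution supported in $[0,\infty)$ is determined by its Laplace transform. Hence
\[
\sum_{l=0}^k(-\tau)^l\int_N\psi^{(l)}(F)\,\Phi_{k,l}\wedge\frac{\omega_\tau^{m+l}}{(m+l)!}=\frac{(2\pi)^n}{m!}\,\Lambda_kE_m(\psi).
\]
By Propositions \ref{pointwise} and \ref{mass}, applied to $h(t)$, each term with $l\ge1$ is at most $C\tau\log^k(e/\tau)$ in absolute value. Since $\Phi_{k,0}=(2\pi)^kc_k$, we conclude that
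\begin{equation}\label{step1}
\Big|\int_N\psi(F)\,c_k(h(\tau))\wedge\omega_\tau^m-(2\pi)^m\Lambda_kE_m(\psi)\Big|\le C\tau\log^n(e/\tau).
\end{equation}

\vskip 1mm

(\textbf{Step II}) \emph{From time $\tau$ to time $0$.} Let $\Psi_i$ be the embeddings of larger and larger domains of $N$ into $M$ that realize the convergence. Put $\eta_i=\psi(F)\circ\Psi_i^{-1}$, extended by zero, and
\[
\mathcal I_i(t)=\int_M\eta_i\,c_k(g_i(t))\wedge\omega_i(t)^m.
\]
The metrics and the complex structures converge smoothly at time $\tau$. So $\mathcal I_i(\tau)$ converges to the integral in (\ref{step1}).

By (\ref{Fbounds}) we have $|dd^c\psi(F)|_{h(\tau)}\le C$. Hence, for $i$ large depending on $\tau$, the function $\eta_i$ is supported in the $g_i(1)$-ball of radius $L$ about $o$, and
\[
|\eta_i|+|dd^c\eta_i|_{g_i(\tau)}\le C.
\]
Every $g_i$ satisfies (\ref{type3}) with the same $a$. Proposition \ref{continuity} therefore gives $|\mathcal I_i(\tau)-\mathcal I_i(0)|\le C\tau\log^n(e/\tau)$. Combining this with (\ref{step1}), we get
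\begin{equation}\label{step2}
\limsup_{i\to\infty}\big|\mathcal I_i(0)-(2\pi)^m\Lambda_kE_m(\psi)\big|\le C\tau\log^n(e/\tau).
\end{equation}

\vskip 1mm

(\textbf{Step III}) \emph{Comparison of the cutoff functions.} Chern forms are scale invariant, so
\[
\mathcal I_i(0)=R_i^{-2m}\int_M\eta_i\,c_k\wedge\omega^m.
\]
The $g_i(0)$-distance from $o$ is $r/R_i$. By (\ref{dist}) it differs from the $g_i(\tau)$-distance by at most $C\sqrt\tau$. The pullback of the latter distance by $\Psi_i$ converges locally uniformly to the $h(\tau)$-distance from $p$. That distance differs from $\sqrt{2F}$ by at most $C\sqrt\tau$, by (\ref{Fbounds}). It follows that for large $i$ both $\eta_i$ and $\psi(r^2/2R_i^2)$ are supported in $B(CR_i)$, and that
\[
\limsup_{i\to\infty}\ \sup_M\big|\eta_i-\psi(r^2/2R_i^2)\big|\le C\sqrt\tau.
\]
Now (\ref{variation}) and (\ref{step2}) give
\[
\limsup_{i\to\infty}\Big|R_i^{-2m}\int_M\psi\Big(\frac{r^2}{2R_i^2}\Big)c_k\wedge\omega^m-(2\pi)^m\Lambda_kE_m(\psi)\Big|\le C\sqrt\tau.
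\]
The left side does not depend on $\tau$. Letting $\tau\to0$ proves (\ref{goal}).

\vskip 1mm

For $k=n$, (\ref{variation}) says that $c_n$ is absolutely integrable. Taking $\psi(0)=1$ in (\ref{goal}) and using dominated convergence, we obtain (1).

For $k<n$, the substitution $y=\rho^2/2$ turns (\ref{goal}) into (2) for $\varphi(\rho)=\psi(\rho^2/2)$. Every continuous $\varphi$ with compact support is a uniform limit of such functions with supports in a fixed interval, and (\ref{variation}) lets us pass to the limit. For $k=0,1$ the form $c_k\wedge\omega^{n-k}$ is nonnegative, so we may approximate the indicator function from above and below. This proves (2), and the case $k=0$ gives $\Lambda_0=\nu$.

Finally, $\Lambda_k\ge0$ because $d_j\ge1$, and
\[
\sum_{k=0}^n\Lambda_k=\prod_{j=1}^n\frac{1+(d_j-1)}{d_j}=1=\chi(M).
\]
This proves (3).
\end{proof}

Since $\sum_k\Lambda_kz^k=\nu\prod_j(1+(d_j-1)z)$, the theorem shows that the $d_j$ can be read off from the Chern forms of the initial metric. We now answer Question \ref{q2} for the class $\E_n$.

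\begin{corollary}[\textbf{The sharp Cohn-Vossen inequality}]\label{CVcor}
Every $M\in\E_n$ satisfies
\[
0\le\int_Mc_n\le(1-\nu^{1/n})^n<\chi(M).
\]
The middle inequality is an equality if and only if $d_1=\dots=d_n$, and this occurs for every $\nu\in(0,1]$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{CVcor}]
Put $\theta_j=1/d_j\in(0,1]$. By Theorem \ref{main}, $\nu=\prod\theta_j$ and $\int_Mc_n=\prod(1-\theta_j)$. The inequality of arithmetic and geometric means gives
\[
\Big(\int_Mc_n\Big)^{1/n}+\nu^{1/n}\le\frac1n\sum_j(1-\theta_j)+\frac1n\sum_j\theta_j=1,
\]
with equality exactly when the $\theta_j$ coincide. Equality holds for the product of $n$ copies of a complete plane with nonnegative curvature and total curvature $2\pi(1-\nu^{1/n})$.
\end{proof}

The other degrees give a version of Question \ref{q1} with a universal constant. The equality case $\Lambda_k=0$ interpolates between flatness, for $k=1$, and the splitting of one complex line, for $k=n$.

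\begin{corollary}[\textbf{Universal bounds and splitting}]\label{gap}
Let $M\in\E_n$ and $1\le k\le n$. Then
\[
0\le\Lambda_k\le1-\nu,
\]
and the supremum of $\Lambda_k$ over $\E_n$ is $1$. Moreover, $\Lambda_k=0$ if and only if $M$ is holomorphically isometric to the product of flat $\C^{n-k+1}$ and another K\"ahler manifold.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{gap}]
The bounds follow from Theorem \ref{main}(3). For the product of $\C^{n-k}$ with $k$ nonnegatively curved planes of total curvature $2\pi(1-\theta)$, where $0<\theta<1$, we have $\Lambda_k=(1-\theta)^k$. This tends to $1$ as $\theta\to0$.

If $\Lambda_k=0$, then at least $n-k+1$ of the $d_j$ equal $1$. By Theorem \ref{cao}(1), the corresponding eigenvalues $\kappa_j(o,t)$ vanish for all $t>0$. By Theorem \ref{cao}(2), the flow splits off a flat $\C^{n-k+1}$ for $t>0$. The splitting persists at $t=0$ because the flow is smooth. Conversely, on such a product $c_k$ vanishes identically.
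\end{proof}

We also have a result in the collapsed case. It applies, for example, to products of cigar solitons and to Cao's $U(n)$ invariant steady soliton.

\begin{theorem}[\textbf{Equality for steady solitons}]\label{steady}
Let $(M^n,\omega)$ be a complete steady gradient K\"ahler-Ricci soliton, so that $\Ric=dd^cf$ and $X=\nabla^{1,0}f$ is holomorphic. Assume that the bisectional curvature is nonnegative, that $\Ric>0$, and that $f$ has a critical point. Then $c_n$ is absolutely integrable and
\[
\int_Mc_n=\chi(M)=1.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{steady}]
Let $p$ be the critical point, and normalize $f(p)=0$. The function $f$ is strictly convex, so $M$ is contractible and $f\ge0$. The soliton identity $S+|X|^2=S(p)$ bounds both $|X|$ and $S$. By (\ref{components}) the whole curvature tensor is bounded. So Proposition \ref{local} applies with $F=f$ and $A=B=\Rc$.

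First take $k=0$ and $s=1/\lambda$ in (\ref{loc}). This gives
\[
\int_Me^{-\lambda f-|X|^2}\,\frac{(\lambda\omega+\Ric)^n}{n!}=\frac{(2\pi)^n}{\det\Rc(p)}.
\]
We drop $\lambda\omega$ and let $\lambda\to0$ to obtain $\int_M\sigma_n(\Rc)\,dV<\infty$. By Proposition \ref{pointwise}, all the forms $\Phi_{n,l}\wedge\omega^l$ are absolutely integrable.

Next take $k=n$ and $s=0$. Then
\[
\sum_{l=0}^n\frac{\lambda^l}{l!}\int_Me^{-\lambda f}\,\Phi_{n,l}\wedge\omega^l=(2\pi)^n.
\]
As $\lambda\to0$, dominated convergence leaves only the term $l=0$. Hence $\int_Mc_n=1$.
\end{proof}

\begin{remark}\label{ricci}
Theorem \ref{main} has no analogue for powers of the Ricci form. Fix $n\ge2$ and $0<\nu<1$. Cao's $U(n)$ invariant expanding soliton \cite{Cao2} with volume ratio $\nu$ has $d_1=\dots=d_n=\nu^{-1/n}$, and so does the product in the proof of Corollary \ref{CVcor}. The integral $\int(\Ric/2\pi)^n$ equals $n^n(1-\nu^{1/n})^n$ for the first metric \cite{WZ}, and $n!\,(1-\nu^{1/n})^n$ for the second. The step that fails is Proposition \ref{continuity}. The transgression of $\Ric^k$ is $kS\Ric^{k-1}$, which is not bounded by $\sigma_k(\Rc)$ when $k\ge2$.
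\end{remark}

\begin{remark}
By \cite{Liu4}, a complete noncompact K\"ahler manifold with positive bisectional curvature belongs to $\E_n$ as soon as it carries one nonconstant holomorphic function of polynomial growth. For the remaining manifolds with positive bisectional curvature, $c_n$ is absolutely integrable by \cite{DPS} and Proposition \ref{pointwise}. Theorems \ref{main} and \ref{steady} suggest that its integral is then exactly $1$. We have not proved this.
\end{remark}

\end{document}
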